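\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A sharp condition for Lipschitz regularity]{A sharp condition for Lipschitz regularity in two-phase free boundary problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that viscosity solutions to two-phase free boundary problems need not be Lipschitz, even when one uniformly elliptic operator governs both phases and the condition $u_\nu^+=G(u_\nu^-)$ is isotropic. For $n\ge 8$ and $G$ of power type, Lipschitz regularity holds for all operators if and only if $\liminf_{t\to\infty}|G(t)/t-1|=0$. We also show that the Alt--Caffarelli--Friedman estimate fails for convex operators in $\R^3$.
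\end{abstract}

\maketitle

\section{Introduction}

We study the two-phase problem
\begin{equation}\label{fb}
\begin{cases}
\F(D^2u)=0 & \text{in } B_1^+(u)\cup B_1^-(u),\\
u_\nu^+=G(u_\nu^-) & \text{on } F(u):=\partial B_1^+(u)\cap B_1,
\end{cases}
\end{equation}
in the unit ball of $\R^n$. The phases are $B_1^+(u)=\{u>0\}$ and $B_1^-(u)=\{u\le0\}^\circ$, and $u_\nu^\pm$ are the slopes of $u$ on the two sides of the free boundary $F(u)$. The operator $\F$ is uniformly elliptic, $\F(0)=0$, and
\begin{equation}\label{Ge}
G:(0,\infty)\to(0,\infty)\ \text{ is $C^2$, strictly increasing and unbounded.}
\end{equation}

Solutions are Lipschitz when $\F$ is the Laplacian, and for every $\F$ when $n=2$. In higher dimensions De Silva and Savin \cite{DS1} proved Lipschitz regularity provided $G'(t)\to1$ at infinity, and left open whether \eqref{Ge} alone is enough. Our main result is that it is not.

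\begin{thm}\label{T1}
Let $n\ge8$, and let $G$ satisfy \eqref{Ge} and
\[\liminf_{t\to\infty}\,|G(t)/t-1|>0.\]
Then there are a uniformly elliptic operator $\F$ and a viscosity solution to \eqref{fb} which is not Lipschitz in any neighborhood of the origin.
\end{thm}

The converse holds when $G$ is of power type, by which we mean that
\begin{equation}\label{R}
C^{-1}G(t)\le tG'(t)\le CG(t),\qquad t^2|G''(t)|\le CG(t)\qquad\text{for $t$ large.}
\end{equation}

\begin{thm}\label{T2}
Let $n\ge2$, and let $G$ satisfy \eqref{Ge}, \eqref{R} and
\begin{equation}\label{one}
\liminf_{t\to\infty}\,|G(t)/t-1|=0.
\end{equation}
Then every bounded viscosity solution to \eqref{fb} satisfies
\[\|\nabla u\|_{L^\infty(B_{1/2})}\le C\big(n,\lambda,\Lambda,G,\|u\|_{L^\infty(B_1)}\big),\]
where $\lambda,\Lambda$ are the ellipticity constants of $\F$.
\end{thm}

Thus, for $n\ge 8$ and $G$ of power type, \eqref{one} is necessary and sufficient. Among the laws $G(t)=Kt^p$, only $G(t)=t$ gives Lipschitz regularity for all operators. On the other hand, an oscillating law such as $G(t)=t\exp(\frac12\sin\log t)$ does give it.

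We prove three more negative results in Section 4.
\begin{itemize}
\item For $n\ge8$ and every $G$ other than the identity, including $\sqrt{1+t^2}$, there is an operator with a global Lipschitz two-phase solution which is not a two-plane function.
\item For $n=4$ and $G(t)=Kt$ with $K$ large, solutions can have any H\"older exponent $\alpha\in(0,1)$.
\item For $n=3$, the Alt--Caffarelli--Friedman functional can be unbounded for a convex, homogeneous operator close to the Laplacian. Lipschitz regularity fails for this operator if $G$ is allowed to depend on the normal.
\end{itemize}

The idea behind Theorem \ref{T1} is as follows. Let $w$ be a homogeneous function which is $C^1$ across its zero set and solves different equations on the two sides. Its one-sided Hessians differ by a semidefinite matrix of rank one, so no uniformly elliptic operator vanishes on both. Multiplying $w^+$ by $K\neq1$ does not help, because the same Hessian reappears at another scale. However, if $w$ is first twisted along a logarithmic spiral, then it reappears rotated. We find a function $w$ of degree one for which these pairs are the only obstruction, and an arbitrarily small rotation removes them. The resulting solution is stable enough that its slope can be made to drift to infinity.

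For the Laplacian, Lipschitz regularity rests on the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, which Caffarelli brought to the viscosity setting (see \cite{CS}). Caffarelli, De Silva and Savin \cite{CDS} treated the plane, allowing two different operators and anisotropic laws. The method of \cite{DS1} was recently adapted to the $p$-Laplacian by Ferrari and Lederman \cite{FL}; see also \cite{NST} for a singularly perturbed problem. Global Lipschitz solutions were classified in \cite{DS2} for concave homogeneous operators.

The closest negative result is due to Fern\'andez-Real \cite{FR}. His solutions of the Bellman equation in $\R^4$ give non-Lipschitz solutions when the phases are governed by two \emph{different} linear operators. We follow Nadirashvili and Vl\u{a}du\c{t} \cite{NV} in building the operator from the Hessians of a given function. Cartan's isoparametric cubics were first used for this purpose in \cite{NTV}. The proof of Theorem \ref{T2} combines the flatness theory of \cite{DFS}, used as in \cite{DS1}, with the doubling argument of Ishii and Lions \cite{IL}. The latter was applied to a two-phase problem for the infinity Laplacian in \cite{ATU}.

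Sections 2 and 3 are devoted to Theorems \ref{T1} and \ref{T2}. Section 4 contains the remaining examples and some open cases.

\section{The proof of Theorem \ref{T1}}

We use the notion of solution in \cite{DS1}. The class $\mathcal E(\lambda,\Lambda)$ consists of the operators with $\F(0)=0$ and $\lambda\|N\|\le\F(M+N)-\F(M)\le\Lambda\|N\|$ for $N\ge0$.

\begin{defn}\label{def}
A continuous function $u$ is a viscosity solution to \eqref{fb} if it solves the equation in the viscosity sense in each phase, and the following holds. Let $x_0\in F(u)$, $a,b>0$, and $\varphi\in C^2$ with $\varphi(x_0)=0$, $|\nabla\varphi(x_0)|=1$. If $a\varphi^+-b\varphi^-$ touches $u$ at $x_0$ from below then $a\le G(b)$, and if it touches from above then $a\ge G(b)$.
\end{defn}

A family of symmetric matrices is \emph{uniformly hyperbolic} if, for some $c>0$, all its members satisfy $\lambda_{\max}(\pm M)\ge c\|M\|$. This property survives perturbations which are small compared to $\|M\|$. For $A\ge1$ we write $\mathcal P_A(M)=A\tr M^+-\tr M^-$ for Pucci's operator.

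\begin{lem}\label{oper}
If $0\in\mathcal H$ and $\mathcal H-\mathcal H$ is uniformly hyperbolic, then some uniformly elliptic operator vanishes on $\mathcal H$.
\end{lem}

\begin{proof}
Choose $A$ so that $\mathcal P_A\ge0$ on $\mathcal H-\mathcal H$, and set $\F(M)=\inf_{H\in\mathcal H}\mathcal P_A(M-H)$.
\end{proof}

We identify $\R^8$ with the traceless Hermitian $3\times3$ matrices, with inner product $\tr(xy)$. The group $SU(3)$ acts isometrically by conjugation. Let
\[\C^\pm=\{x\ne0:\ \pm\det x\ge0\},\qquad \C=\C^+\cap\C^-.\]
The ordered eigenvalues of $x$ can be written as
\[(\ell_1,\ell_2,\ell_3)=r\cos\theta\,\tfrac{(1,0,-1)}{\sqrt2}+r\sin\theta\,\tfrac{(1,-2,1)}{\sqrt6},\qquad r=|x|,\quad|\theta|\le\tfrac\pi6,\]
and then $3\sqrt6\det x=r^3\sin3\theta$.

Let $E_{ij}$ be the plane of matrices supported in the entries $ij$ and $ji$. At a diagonal matrix, the Hessian of an invariant function $f(\ell)$ is block diagonal. It equals $D^2f$ on the diagonal matrices, and $(f_i-f_j)/(\ell_i-\ell_j)$ times the identity on $E_{ij}$. For $f=r\phi(\theta)$ and $r=1$, its eigenvalues are therefore $0$ in the radial direction, $m=\phi+\phi''$ in the $\theta$ direction, and $\mu_{ij}=\phi+k_{ij}\phi'$ on $E_{ij}$, where
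\[k_{12}=\cot(\tfrac\pi6+\theta),\qquad k_{13}=-\tan\theta,\qquad k_{23}=-\cot(\tfrac\pi6-\theta).\]

\begin{lem}\label{cone}
There are $A>1$ and a function $w_+=r\phi(\theta)$, smooth in a conical neighborhood of $\C^+$ and positive in its interior, with $\phi(0)=0$, $\phi'(0)=1$, and
\[m<0,\quad\mu_{23}<0,\quad\mu_{12}>0,\quad c\theta^2\le\mu_{13}\le C\theta^2,\quad\mathcal P_A(D^2w_+)=0\qquad\text{in }\C^+.\]
\end{lem}

\begin{proof}
Consider the linear equation
\begin{equation}\label{ode}
m+2\mu_{23}+2A(\mu_{12}+\mu_{13})=0.
\end{equation}
It reads $(\omega\phi')'+(3+4A)\omega\phi=0$, with $\omega=\sin^2(\frac\pi6-\theta)\big(\sin(\frac\pi6+\theta)\cos\theta\big)^{2A}$. Let $\phi$ be the regular solution with $\phi(\pi/6)=1$. It is analytic and even in $\theta-\pi/6$, hence an analytic function of $\sin3\theta$. This gives the smoothness of $w_+$.

For $A=1$ the equation is $\Delta_{S^7}\phi+7\phi=0$. The function $\sin3\theta$ is a positive Dirichlet eigenfunction on $\{\theta>0\}$ with eigenvalue $27$, so $\phi>0$ on $[0,\pi/6]$. Next, the function $\cos(\frac\pi6-\theta)-\sqrt3/2$ vanishes at $0$ and has $m=\mu_{23}=-\sqrt3/2$, $\mu_{13}\ge0$, $\mu_{12}>0$. For large $A$ it is a strict subsolution, and $\phi$ has a zero by Sturm comparison. At the first $A>1$ for which a zero appears in $[0,\pi/6]$, we have $\phi(0)=0$ and $\phi>0$ on $(0,\pi/6]$. The equation then gives $\phi'>0$ on $[0,\pi/6)$. We normalize $\phi'(0)=1$.

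By \eqref{ode}, $m(0)=-2\sqrt3(A-1)$ and $3m(\pi/6)=-4A\phi(\pi/6)$, and both are negative. Since $\mu_{ij}'=k_{ij}(m-\mu_{ij})$ and $k_{ij}\phi'=\mu_{ij}-\phi$, differentiating \eqref{ode} at a zero of $m$ gives
\[\phi'm'=2\mu_{23}^2+2A(\mu_{12}^2+\mu_{13}^2)>0.\]
This cannot happen at the largest zero, so $m<0$. Clearly $\mu_{12}>0$. The claims on $\mu_{13}$ and $\mu_{23}$ follow by integrating
\[(\mu_{13}\cos\theta)'=-m\sin\theta,\qquad\big(\mu_{23}\sin(\tfrac\pi6-\theta)\big)'=-m\cos(\tfrac\pi6-\theta)\]
from $0$ and from $\pi/6$ respectively. With these signs, \eqref{ode} is Pucci's equation.
\end{proof}

Set $w_-(x)=-w_+(-x)$, let $w=w_\pm$ in $\C^\pm$, and write
\[X=D^2w_+,\qquad Y=D^2w_-.\]
Both are homogeneous of degree $-1$. For $x\in\C$, let $e\in\mathbb C^3$ be a unit vector with $xe=0$. The tangent space to $\C$ at $x$ is $T=V\oplus E$, where
\[V=\{y:\ ye=0\},\qquad E=\{ve^*+ev^*:\ v\perp e\}\cong e^\perp\]
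have real dimensions $3$ and $4$. If $x$ is diagonal, $V=\R x\oplus E_{13}$ and $E=E_{12}\oplus E_{23}$. At $x$ we have $\nabla w_\pm=\nu$, the unit normal. The matrices $X(x)$ and $Y(x)$ have kernel $V$, have $\nu$ as an eigenvector, and satisfy
\begin{equation}\label{onC}
X|_E=Y|_E=\sqrt6\,\frac{x}{|x|^2}\Big|_{e^\perp},\qquad X-Y=\frac{2m(0)}{|x|}\,\nu\otimes\nu.
\end{equation}

\begin{lem}\label{hess}
Let $p,p'\in\C^+$ and $q\in\C^-$.
\begin{enumerate}
\item The matrices $X(p)$ and $X(p)-X(p')$ form a uniformly hyperbolic family, and $\tr X(p)<0<\tr Y(q)$.
\item If $x\in\C$, $\xi\in T$ and $\partial_\xi X(x)\le0$ on $T$, then $\xi=0$.
\item The map $X$ is bi-Lipschitz on compact subsets of $\C^+$.
\item For every rotation $R$,
\[\lambda_{\max}\big(R^TX(p)R-Y(q)\big)\ge c\big(\theta(p)^2/|p|+\theta(q)^2/|q|\big).\]
\item If $X(p)\le Y(q)$, then $p=q\in\C$.
\end{enumerate}
\end{lem}

\begin{proof}
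(1) follows from $\mathcal P_A(X)=0$, $X\neq0$ and $A>1$.

(2) Along $\C$, the trace of $X$ on $T$ vanishes and $\nu$ is an eigenvector. Hence $\partial_\xi X$ is traceless on $T$, and so it vanishes on $T\times T$. Differentiating $X(x)x=0$ gives
\begin{equation}\label{euler}
X\xi=-(\partial_\xi X)x.
\end{equation}
The left side lies in $T$ and the right side is normal, so $\xi\in V$. Moving in the direction $\xi$ does not change $e$. By \eqref{onC}, $\partial_\xi(x/|x|^2)=0$, and thus $\xi=0$.

(3) We check that $X$ is an injective immersion. Off $\C$, the kernel of $X(p)$ is $\R p$, so $X(p)$ determines $p$ by homogeneity. On $\C$ the kernel determines the line of $e$, and \eqref{onC} determines $p$. If $\partial_\xi X=0$, then $\xi\in\ker X$ by \eqref{euler}. Hence $\xi=0$, by homogeneity off $\C$ and by (2) on $\C$.

(4) We have $R^TX(p)R\ge c\theta(p)^2/|p|$ on a subspace of dimension $4$, and $Y(q)\le0$ on a subspace of dimension $5$. These meet nontrivially. Then exchange the roles of $p$ and $q$.

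(5) By (4), $p,q\in\C$. The nonnegative eigenspaces of $X(p)$ span five dimensions, and so do the nonpositive eigenspaces of $Y(q)$. A nonzero vector in both spans lies in both kernels. A nonzero traceless Hermitian matrix has rank at least two, so $p$ and $q$ have the same null line. By \eqref{onC}, the traceless matrix $p/|p|^2-q/|q|^2$ is nonpositive. Hence $p=q$.
\end{proof}

Next we choose the direction of the twist. Let $\mathfrak g\subset\mathfrak{so}(8)$ be the Lie algebra of the action of $SU(3)$, and let $P_E$ be the projection onto $E$. We fix $\Omega\in\mathfrak{so}(8)$ such that
\begin{equation}\label{Om}
P_E(\Omega-S)|_V\ne0\qquad\text{for all $S\in\mathfrak g$ and all $e$.}
\end{equation}
Almost every $\Omega$ will do. Indeed, for fixed $e$ the map $\Omega\mapsto P_E\Omega|_V$ is onto a space of dimension $12$. The image of $\mathfrak g$ has dimension at most $4$, because the stabilizer of the line of $e$ has codimension $4$ and preserves $V$. So we exclude subspaces of codimension at least $8$, parametrized by the $4$-dimensional manifold $\mathbb{CP}^2$.

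Write $R_\sigma=e^{\sigma\Omega}$. Let $X_\delta(p)$ and $Y_\delta(p)$ be the Hessians at $x=p$ of the functions
\[x\mapsto w_\pm\big(R_{\delta\log(|x|/|p|)}\,x\big).\]
They are smooth in $(\delta,p)$ and homogeneous of degree $-1$, with $X_0=X$, $Y_0=Y$. Since $\nabla w_+=\nabla w_-$ on $\C$, the chain rule gives
\begin{equation}\label{J}
X_\delta-Y_\delta=J^T(X-Y)J\quad\text{at }p\in\C,\qquad J=I+\delta\,\frac{(\Omega p)\otimes p}{|p|^2}.
\end{equation}

The following proposition is the key step. The rate $\delta$ of the twist may be any fixed multiple of the angle $\eps$, and this is what allows $G(t)/t$ to be close to $1$.

\begin{prop}\label{key}
Given $N\ge1$, the following holds for all small $\eps>0$. If $|\delta|\le N\eps$, $p\in\C^+$, $q\in\C^-$, $|p|=1$ and $N^{-1}\le|q|\le N$, then
\[\lambda_{\max}\big(R_\eps^TX_\delta(p)R_\eps-Y_\delta(q)\big)\ge N\eps\,(\eps+|p-q|).\]
\end{prop}

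\begin{proof}
Call the matrix $Z_\delta$, and set $d=\eps+|p-q|$. Suppose that $Z_\delta\le N\eps d\,I$ along a sequence with $\eps\to0$. We pass to subsequences freely. By Lemma \ref{hess}(5), $p$ and $q$ converge to the same point $x_0\in\C$. Let $z$ be a point of $\C$ on the segment $[p,q]$.

We first remove $\delta$. The matrix $Z_\delta-(X_\delta-Y_\delta)(z)$ is $O(d)$, and so is its derivative in $\delta$. By \eqref{J}, $Z_\delta=J^TZ_0J+O(|\delta|d)$. Therefore
\begin{equation}\label{Z0}
Z_0\le C\eps d\,I.
\end{equation}
Let $\xi,\eta,\kappa$ be the limits of $(p-z)/d$, $(q-z)/d$ and $\eps/d$, so that $\kappa+|\xi-\eta|=1$. Restrict \eqref{Z0} to the tangent space at $z$, where $X(z)=Y(z)$, and divide by $d$. In the limit we find
\[B:=\frac{d}{d\sigma}\Big|_{\sigma=0}\Big(R_{\kappa\sigma}^TX(x_0+\sigma\xi)R_{\kappa\sigma}-Y(x_0+\sigma\eta)\Big)\le0\quad\text{on }T=T_{x_0}\C.\]

We compute $Bv$ for $v\in V$, in a basis of $\mathbb C^3$ which diagonalizes $x_0$. The eigenvalues of $x_0$ are simple, so $\xi=Sx_0+\xi_0$ with $S\in\mathfrak g$ and $\xi_0$ diagonal. By invariance, the derivative of the first term is $\partial_{\xi_0}X+[S-\kappa\Omega,X]$. The vector $(\partial_{\xi_0}X)v$ is normal. For $v=x_0$ this follows from \eqref{euler}, and for $v\in E_{13}$ it vanishes because $\mu_{13}=O(\theta^2)$. The same computation applies to $Y$. Since $Xv=Yv=0$, the tangential part of $Bv$ equals
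\[X|_E\,P_E(\kappa\Omega-S')v\qquad\text{for some $S'\in\mathfrak g$ independent of $v$.}\]
It lies in $E$, so $\langle Bv,v\rangle=0$. As $B\le0$ on $T$, this tangential part must vanish. Now $X|_E$ is invertible, and \eqref{Om} forces $\kappa=0$.

Thus $\eps=o(d)$. By \eqref{Z0} and Lemma \ref{hess}(4), $\theta(p)$ and $\theta(q)$ are $o(d)$, so $\xi,\eta\in T$. Differentiating the second identity in \eqref{onC} along $\C$, we see that $B=\partial_{\xi-\eta}X$ on $T\times T$. Since $|\xi-\eta|=1$, this contradicts Lemma \ref{hess}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We work in $\R^8$. For $n>8$ one adds variables on which $u$ does not depend. Fix $b_0$ such that $|\log(G(b)/b)|\ge c>0$ for $b\ge b_0$, and let $\eps>0$ be small. Constants below do not depend on $\eps$.

\smallskip
{\it Step 1: the function $u$.} Choose a smooth function $\delta_0(b)$ with
\begin{equation}\label{rate}
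|\delta_0(b)\log(G(b)/b)-\eps|\le\eps^2\qquad\text{for }b\ge b_0.
\end{equation}
In particular $|\delta_0|\le C\eps$. Let $b(t)\ge b_0$ be smooth on $\R$, constant for $t\ge0$, with $b(t)\to\infty$ as $t\to-\infty$. Put
\[a(t)=G(b(t)),\qquad\delta(t)=\delta_0(b(t)),\qquad\Theta'=\delta.\]
We make $b$ vary so slowly that, on each interval $I_t=\{t':|t'-t|\le|\log\frac{a(t)}{b(t)}|+\frac1\eps\}$,
\begin{equation}\label{slow}
\Big\|\frac a{a(t)}-1\Big\|_{C^2}+\Big\|\frac b{b(t)}-1\Big\|_{C^2}+\big\|\Theta-\Theta(t)-\delta(t)(\cdot-t)\big\|_{C^4}\le\eps^2.
\end{equation}
It suffices to pass from $b_0+j$ to $b_0+j+1$ along a fixed smooth step, stretched by a large factor depending on $j$.

Let $h\ge0$ be smooth away from the origin and homogeneous of degree $0$, with $h(z)=\langle\nu,\Omega z\rangle^2/|z|^2$ on $\C$. For $x\ne0$ write $t=\log|x|$ and $z=R_{\Theta(t)}x$. Set $u(0)=0$ and
\begin{equation}\label{u}
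u(x)=\frac{|x|}{\sqrt{1+\delta(t)^2h(z)}}\int_t^{t+w(z)/|z|}a(\tau)\,d\tau\qquad\text{if }z\in\C^+,
\end{equation}
with $b$ in place of $a$ if $z\in\C^-$. The integral gains one derivative, so away from the origin $u$ is $C^3$ up to the boundary of each phase. By \eqref{slow}, $a$ and $b$ are $O(|x|^{-\eps^2})$, so $u$ is continuous at $0$.

On $F(u)\setminus\{0\}$ the gradient of $x\mapsto w(z)$ has length $|J^T\nu|=\sqrt{1+\delta^2h}$. Hence
\[u_\nu^+=a(t)=G(b(t)),\qquad u_\nu^-=b(t).\]
So the free boundary condition holds there classically, and $u$ is not Lipschitz near $0$.

At the origin there is nothing to check, since no ball contained in either phase touches it. Otherwise $\C^+$ would contain a closed hemisphere. But the matrices $I-3ee^*$ have negative determinant, and their sum over an orthonormal basis is zero, so every closed half-space contains one of them.

\smallskip
{\it Step 2: the operator.} Let $\mathcal H$ consist of $0$ and the Hessians of $u$ in the two phases. By Lemma \ref{oper}, it remains to show that $\mathcal H-\mathcal H$ is uniformly hyperbolic.

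Give a point $x$ the label $p=z/a(t)$ if $u(x)>0$, and $p=z/b(t)$ if $u(x)<0$. In each phase $\log|p|$ is a function of $t$ with derivative $1+O(\eps^2)$. By \eqref{slow},
\begin{equation}\label{D2}
D^2u(x)=R_{\Theta(t)}^T\big(X_{\delta(t)}(p)+O(\eps^2/|p|)\big)R_{\Theta(t)}
\end{equation}
in the positive phase, and the same holds with $Y$ in the negative phase. By Lemma \ref{hess}(1), these matrices are uniformly hyperbolic, with norm comparable to $1/|p|$. Hence there is $N$ such that differences are uniformly hyperbolic when the norms of the labels differ by a factor larger than $N$. For the remaining pairs $x,x'$ there are two cases.

\smallskip
{\it Case 1: same phase,} say the positive one. Then $|t-t'|\le2\log N$. After a dilation, a rotation and division by a constant, the Hessian of $u$ on an annulus containing both points has the form $X(z)+\mathcal R(z)$, with $\|\mathcal R\|_{C^1}\le C\eps$. By Lemma \ref{hess}(3),
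\[\|\mathcal R(z)-\mathcal R(z')\|\le C\eps\|X(z)-X(z')\|,\]
and Lemma \ref{hess}(1) applies.

\smallskip
{\it Case 2: $u(x)>0>u(x')$,} with labels $p,q$. Then
\[t-t'=\log\frac{a(t)}{b(t')}+\log\frac{|p|}{|q|}.\]
Since $t'-\log b(t')$ is increasing, \eqref{slow} shows that $t'\in I_t$. By \eqref{rate} and \eqref{slow},
\[\Theta(t)-\Theta(t')=\eps+\delta(t)\log\frac{|p|}{|q|}+O(\eps^2),\qquad\delta(t')=\delta(t)+O(\eps^2).\]
By homogeneity we may scale both labels so that $|p|=1$. Then \eqref{D2} shows that $D^2u(x)-D^2u(x')$ is conjugate to a positive multiple of
\[R_\eps^TX_{\delta(t)}(p)R_\eps-Y_{\delta(t)}(q)+O\big(\eps(\eps+|p-q|)\big).\]
We apply Proposition \ref{key} with a constant large enough to absorb the error. For small $\eps$, this matrix has an eigenvalue larger than $\eps^2$. Its norm is bounded, and its trace is at most $-c$ by Lemma \ref{hess}(1). Once $\eps$ is fixed, these differences are uniformly hyperbolic as well.
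\end{proof}

\section{The proof of Theorem \ref{T2}}

In this section $\F\in\mathcal E(\lambda,\Lambda)$, and constants may depend on $n,\lambda,\Lambda$. We use only two properties of a solution: the equation holds in $\{u\ne0\}$, and the touching condition of Definition \ref{def} holds at every zero of $u$. Near a zero outside $F(u)$ the solution vanishes identically, so the condition is empty there.

Both properties pass to locally uniform limits of $u$, $\F$ and $G$. For the second, change $a,b$ slightly and replace $\varphi$ by $\varphi\mp|x-x_0|^2\pm C\varphi^2$. This makes the contact strict and excludes nearby contacts inside the phases.

We begin with a version of the H\"older estimate in \cite{DS1} which uses only one value of $G$.

\begin{lem}\label{holder}
Let $G$ be increasing with $1/2\le G(1)\le2$, and let $u$ be a solution with $|u|\le N$ in $B_1$. Then $\|u\|_{C^{0,\alpha}(B_{1/2})}\le C(N)$ for some $\alpha>0$.
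\end{lem}

\begin{proof}
Both $u^\pm$ are subsolutions of Pucci's equation. If $\{u<0\}$ fills a small fraction of a ball, then $\sup u^-$ drops by a factor $16$ when the radius is halved. Otherwise $\sup u^+$ drops by a fixed factor, by the weak Harnack inequality (see \cite{CC} for both facts).

Let $u(x_0)>0$, $x_0\in B_{3/4}$, and let $y_0$ be a nearest zero of $u$, at a small distance $d$. Applying the alternative to dyadic balls around $y_0$, we find that either $u(x_0)\le CNd^\alpha$, or $u^-\le CNd^2$ in $B_{2d}(x_0)$.

In the second case let $\varphi$ be the positive multiple of $|x-x_0|^{-\gamma}-d^{-\gamma}$ with $|\nabla\varphi(y_0)|=1$, where $\gamma$ is large. The Harnack inequality and comparison give
\[u\ge c\,\frac{u(x_0)}d\,\varphi^+-CNd\,\varphi^-\qquad\text{in }B_{2d}(x_0)\setminus B_{d/2}(x_0).\]
Hence $c\,u(x_0)/d\le G(CNd)\le2$. The negative phase is symmetric, so $|u|\le C(N)d^\alpha$. Interior estimates complete the proof.
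\end{proof}

The main step is a rigidity statement at a slope where the gradient does not jump.

\begin{prop}\label{liou}
Let $G$ be increasing and $C^1$, with $G(1)=1$ and $G'(1)>0$. Let $u$ be a solution in $\R^n$.
\begin{enumerate}
\item If $u(x)-u(y)-|x-y|$ attains its supremum, then $u$ is $1$-Lipschitz.
\item Suppose that $u$ is $1$-Lipschitz, and that for some unit vector $e$ and some $\alpha\in(0,1)$,
\begin{equation}\label{ray}
|u(re)-u(0)|\ge r-Cr^{1+\alpha}\qquad\text{for all small }r>0.
\end{equation}
Then $u$ is affine with slope $1$.
\end{enumerate}
\end{prop}

We need a test function adapted to the linearized free boundary condition. Let $\gamma=G'(1)$ and $\zeta(s)=\gamma s^+-s^-$. Let $k\ge0$ be compactly supported in $(-1,1)$, smooth away from $0$, and equal to $|s|$ near $0$. Fix $p$ with $p(p-1)>0$. For $\rho=s-t>0$ and a small $\tau>0$, set
\[\psi(s,t)=\big(\zeta(s)-\zeta(t)\big)^p+\tau\rho^p\big(k(s/\rho)+k(t/\rho)\big).\]
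Then $\psi$ is comparable to $\rho^p$. Off the axes,
\begin{equation}\label{psi}
|D^j\psi|\le C\rho^{p-j}\ \ (j=1,2),\quad D^2\psi\ge-C\tau\rho^{p-2}I,\quad(\partial_s-\partial_t)^2\psi\ge c\rho^{p-2}.
\end{equation}
On the axes,
\begin{equation}\label{kink}
\begin{aligned}
\psi_s(0^+,t)-\gamma\psi_s(0^-,t)&=\tau(1+\gamma)\rho^{p-1},\\
\psi_t(s,0^+)-\gamma\psi_t(s,0^-)&=\tau(1+\gamma)\rho^{p-1}.
\end{aligned}
\end{equation}

\begin{lem}\label{two}
There are $\tau,\eta>0$, depending on $p$ and $G$, with the following property. Let $\delta>0$ and $\chi\in C^2$. The function
\[\Phi(x,y)=u(x)-u(y)-|x-y|+\delta\big(\psi(u(x),u(y))-\chi(x)\big)\]
has no local maximum at a pair where $\rho=u(x)-u(y)>0$ and
\[\delta\rho^{p-1}\Big(1+\frac\rho{|x-y|}\Big)\le\eta,\qquad|\nabla\chi(x)|\le\eta\rho^{p-1},\qquad|D^2\chi(x)|\le\eta\rho^{p-2}.\]
\end{lem}

\begin{proof}
Suppose $(x,y)$ is such a maximum. Set $\eps=\delta\rho^{p-1}\le\eta$ and $e=(x-y)/|x-y|$. We fix $\tau$ first and then take $\eta\ll\tau$.

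Assume $u(x)=0$, and freeze $y$. Then $u$ is touched from above at $x$ as in Definition \ref{def}, with any slopes $a>a_0$, $b<b_0$, where
\[a_0=\frac{|e+\delta\nabla\chi|}{1+\delta\psi_s(0^+,u(y))},\qquad b_0=\frac{|e+\delta\nabla\chi|}{1+\delta\psi_s(0^-,u(y))}.\]
By \eqref{kink}, $G(b_0)-a_0=\tau(1+\gamma)\eps+O(\eta\eps)+o(\eps)>0$, a contradiction. If $u(y)=0$, then $u$ is touched from below at $y$ with slopes arbitrarily close to $1/(1-\delta\psi_t(u(x),0^\pm))$, and \eqref{kink} again gives a contradiction.

So $u$ solves the equation and is $C^1$ near both points, where $\nabla u=e+O(\eps)$. Put $c_1=1+\delta\psi_s$ and $c_2=1-\delta\psi_t$, which are $1+O(\eps)$. Expand $\psi$ to second order, and apply \cite[Theorem 3.2]{CIL} to $c_1u(x)-c_2u(y)$. We obtain matrices with $\F(M_1)\ge0\ge\F(M_2)$ whose quadratic forms satisfy
\begin{align*}
c_1M_1[\xi_1]-c_2M_2[\xi_2]\le{}&\frac{|P(\xi_1-\xi_2)|^2}{|x-y|}-\delta D^2\psi\big[(\nabla u(x)\cdot\xi_1,\nabla u(y)\cdot\xi_2)\big]\\
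&+\frac{2\eta\eps}\rho\big(|\xi_1|^2+|\xi_2|^2\big),
\end{align*}
where $P$ is the projection onto $e^\perp$. Taking $\xi_i=\xi/\sqrt{c_i}$ and using \eqref{psi}, we get
\[M_1-M_2\le C\Big(\frac{\eps^2}{|x-y|}+(\tau+\eta)\frac\eps\rho\Big)I\le C(\tau+\eta)\frac\eps\rho\,I.\]
Taking $\xi_1=e/\sqrt{c_1}$ and $\xi_2=-e/\sqrt{c_2}$, we get $(M_1-M_2)[e]\le-c\eps/\rho$. For small $\tau$ and $\eta$, ellipticity gives $\F(M_1)<\F(M_2)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liou}]
(1) Suppose that the maximum $\sigma$ is positive. Take $p=-1$ and $\chi=\kappa\sqrt{1+|x|^2}$. At a fixed maximizing pair, $\psi-\chi\ge c_0>0$ for all small $\kappa$.

Consider $\Phi$ on the closed set where $u(x)-u(y)-|x-y|\ge\sigma/2$, on which $\psi$ is bounded. Wherever $\Phi\ge\sigma+\delta c_0$, we have $\psi-\chi\ge c_0$. Hence $\sigma/2\le\rho\le C/c_0$, and $(x,y)$ lies in a compact set which avoids the diagonal and does not depend on $\delta$. For small $\delta$, $\Phi$ has an interior maximum at such a pair. Choosing first $\kappa$ and then $\delta$ small, we contradict Lemma \ref{two}.

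(2) We claim that $u(x)-u(y)=|x-y|$ for some $x\ne y$. Suppose not. Take $1<p<1+\alpha$ and $\chi=|x|^2$, and maximize $\Phi$ over the pairs in $\overline B_1$ with $u(x)\ge u(y)$. By \eqref{ray}, the maximum is positive for every $\delta$. At a maximizing pair we therefore have
\[\rho>0,\qquad0\le|x-y|-\rho\le C\delta\rho^p,\qquad|x|^2\le C\rho^p.\]
As $\delta\to0$, our assumption forces $\rho\to0$, so $x,y\to0$. Since $p<2$, we have $|\nabla\chi|\le C\rho^{p/2}=o(\rho^{p-1})$ and $|D^2\chi|=o(\rho^{p-2})$. This contradicts Lemma \ref{two} and proves the claim.

Thus $|\nabla u|=1$ at a point where $u\ne0$. Say that $u>0$ and $\nabla u=e_n$ there; the other sign is symmetric. In each phase $u_n\le1$ satisfies Pucci's inequalities \cite[Chapter 5]{CC}. By the strong maximum principle, $\nabla u\equiv e_n$ in a component of $\{u>0\}$. After a translation, $u=x_n$ in $\{x_n>0\}$.

In $\{x_n<0\}$ the function $-u^--x_n$ is a nonnegative supersolution. If it is not identically zero, Hopf's lemma gives $u\ge x_n^+-(1-c)x_n^-$ near $0$. This is impossible since $G(1-c)<1$. Hence $u=x_n$.
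\end{proof}

Finally we recall the flatness theorem of \cite{DFS}, as stated in \cite[Theorem 3.1]{DS1}. If $u$ is uniformly close enough to $G(1)x_n^+-x_n^-$ in $B_1$, then $F(u)$ is a $C^{1,\alpha}$ graph in $B_{1/2}$. The constants depend on $G$ through the modulus of continuity of $G'$ on $[1/2,2]$. Combined with interior and boundary $C^{1,\alpha}$ estimates \cite{CC,LZ} and a covering, it gives $\eps_0,\alpha,C_0>0$ such that the following holds.

\smallskip
(F) {\it If $|G(1)-1|\le\eps_0$, and $u$ is within $\eps_0$ of an affine function of slope $1$ in $B_1$, then $\|\nabla u\|_{C^{0,\alpha}}\le C_0$ in each of the sets $B_{1/2}\cap\{\pm u>0\}$.}
\smallskip

\begin{proof}[Proof of Theorem \ref{T2}]
Choose $t_k\to\infty$ with $G(t_k)/t_k\to1$, and set $G_k(t)=G(t_kt)/t_k$. By \eqref{R}, we may assume that $G_k$ converges in $C^1_{\rm loc}(0,\infty)$ to a function $G_\infty$ as in Proposition \ref{liou}. Moreover (F) holds for $G_k$ with uniform constants.

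Given $N$, we claim that for large $k$ every solution in $\overline B_1$ with $|u|\le N$ and $u(0)=0$ satisfies
\[|u(x)|\le(C_0+3)\,t_k|x|.\]
The theorem follows by applying this around the zeros of $u$, together with interior gradient estimates.

Suppose the claim fails along a subsequence. Dividing by $t_k$, we get solutions $u_k\to0$ for the laws $G_k$ and operators in $\mathcal E(\lambda,\Lambda)$. With $\kappa_k=\|u_k\|_{L^\infty}^{1/2}$, the function
\[u_k(x)-u_k(y)-|x-y|-\kappa_k(|x|+|y|)\]
has a positive maximum, at a pair $(x_k,y_k)\to(0,0)$. Let $\rho_k=u_k(x_k)-u_k(y_k)$ and $\sigma_k=\rho_k-|x_k-y_k|>0$. Then
\begin{equation}\label{max}
u_k(x)-u_k(y)-|x-y|\le\sigma_k+\kappa_k(|x-x_k|+|y-y_k|).
\end{equation}
For $\rho_k\le r_k\to0$, consider $v_k(x)=u_k(x_k+r_kx)/r_k$. By \eqref{max}, its oscillation is locally bounded. If $v_k(0)$ is bounded, Lemma \ref{holder} gives a subsequence converging to a global solution $v$ for $G_\infty$. If not, a subsequence of $v_k-v_k(0)$ converges to an entire solution $v$ of a uniformly elliptic equation. This $v$ has linear growth, so it is affine. In both cases the conclusions of Proposition \ref{liou} hold for $v$.

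First take $r_k=\rho_k$. Then $v(x)-v(y)-|x-y|$ attains its maximum $\lim\sigma_k/\rho_k$ at a pair $(0,\bar y)$ with $v(0)-v(\bar y)=1$. By Proposition \ref{liou}, $\sigma_k=o(\rho_k)$ and $v$ is affine with slope $1$.

Let $r\omega_k(r)$ be the distance in $L^\infty(B_r(x_k))$ from $u_k$ to the affine functions of slope $1$. We have shown that $\omega_k(L\rho_k)\to0$ for every $L\ge1$. Put $R_k=4(|x_k|+\rho_k)$. We claim that $\omega_k(R_k)<\eps_0$ for large $k$.

Otherwise $\omega_k(r_k)=\eps_0$ for some $r_k\le R_k$ with $r_k/\rho_k\to\infty$, and (F) applies to the corresponding $v_k$. Since $\rho_k>|x_k-y_k|$, there are points $z_k\to0$ with $v_k(z_k)\ne0$ and $|\nabla v_k(z_k)|\ge1$. By (F), $|v_k|$ increases by at least $r-C_0r^{1+\alpha}$ over a short distance $r$ from $z_k$ in the direction of $\nabla|v_k|(z_k)$. So the limit $v$ satisfies \eqref{ray}, and it is $1$-Lipschitz by \eqref{max}. It is therefore affine with slope $1$, contrary to $\omega_k(r_k)=\eps_0$.

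Now (F) gives $|\nabla u_k|\le C_0$ in $B_{R_k/2}(x_k)\supset B_{\rho_k}$. For $|x|\ge\rho_k$, the choice of $(x_k,y_k)$ gives $|u_k(x)|\le(1+\kappa_k)|x|+\rho_k\le3|x|$. So the claimed bound holds after all, a contradiction.
\end{proof}

\section{Further examples and final remarks}

\subsection{Global solutions.}
For concave homogeneous operators, a global Lipschitz solution is either a two-plane function or has only one phase \cite{DS2}. For general operators this fails for every law other than the identity.

\begin{thm}
Let $n\ge8$, let $G$ satisfy \eqref{Ge}, and suppose $G(b)\ne b$ for some $b>0$. Then there are a uniformly elliptic operator and a Lipschitz solution $u$ in $\R^n$ which changes sign and is not a two-plane function. All its blow-ups at the origin are rotations of $u$.
\end{thm}

\begin{proof}
Repeat the proof of Theorem \ref{T1} with $b(t)\equiv b$. Then $\delta$ is constant, and the function \eqref{u} satisfies $u(rx)=r\,u(R_{\delta\log r}x)$.
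\end{proof}

\subsection{Dimension four.}
When the jump is large, a slow twist produces a large rotation, and Proposition \ref{key} is not needed.

\begin{thm}\label{T4}
Let $\alpha\in(0,1)$ and $G(t)=Kt$, with $K$ large depending on $\alpha$. Then \eqref{fb} has a solution in $\R^4$, for some uniformly elliptic $\F$, with $\sup_{B_r}|u|=cr^\alpha$.
\end{thm}

\begin{proof}
We start from a homogeneous solution for two different linear operators. Such solutions are known from \cite{FR}, but we need precise information on the Hessian.

Write $z=(x,y)\in\R^2\times\R^2$, $s=|x|^2$, $t=|y|^2$ and $\beta=\alpha/2$. The function
\[w=f(s,t)=s^\beta\,{}_2F_1(-\beta,-\beta;1;-At/s)\]
solves $A\Delta_xw+\Delta_yw=0$. By Euler's integral,
\[f_t=-c\int_0^1\tau^{-\beta}(1-\tau)^\beta(s+A\tau t)^{\beta-1}\,d\tau,\qquad c>0.\]
So $f$ decreases to $-\infty$ in $t$, and we fix $A>0$ with $f(1,1)=0$. The formula also gives $f_{tt}>0$, $f_{st}>0$ and $\Delta_yw=4(tf_t)_t<0$. Hence $f_s>0$, and $f_{ss}<0$ by homogeneity. We use $w$ in $\{|x|\ge|y|\}$, and call its Hessian there $X$. We extend it by $w(x,y)=-w(y,x)$ to a function which is $C^1$ away from $0$.

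The blocks of $X$ are
\[2f_sI+4f_{ss}\,x\otimes x,\qquad2f_tI+4f_{tt}\,y\otimes y,\qquad4f_{st}\,x\otimes y.\]
The largest eigenvalue of the first is $2f_s$, and the smallest eigenvalue of the second is $2f_t$. On compact sets the map $(-f_s,f_t)$ is strongly monotone, so $(s,t)$ and then $z\otimes z$ are Lipschitz functions of $X$. Thus
\begin{equation}\label{emb}
\|X(z)-X(z')\|\ge c\min|z\pm z'|
\end{equation}
on compact subsets of $\{|x|\ge|y|\}\setminus\{0\}$.

Let $R_\sigma$ now denote multiplication of $x+iy$ by $e^{i\sigma}$, so that $w\circ R_{\pi/2}=-w$. Set
\[W(z)=w(R_{\delta\log|z|}z),\qquad u=KW^+-W^-,\qquad\delta\log K=(2-\alpha)\pi/2.\]
The free boundary condition holds classically away from $0$, and no Lipschitz function touches $u$ at $0$.

For small $\delta$ we argue as in Step 2 of the proof of Theorem \ref{T1}. Only Hessians of comparable size matter. Within a phase, the twist perturbs $X$ by an even function which is $O(\delta)$ in $C^1$, and \eqref{emb} applies. In opposite phases, the radii have ratio comparable to $K^{1/(2-\alpha)}$, so the relative rotation is $\pi/2+O(\delta)$. Up to conjugation and scaling, the difference is then $X(p)+X(q)+O(\delta)$, with $p,q$ in a fixed compact set. The matrix $X(p)+X(q)$ is annihilated by $A\tr_x+\tr_y$, and it is nonzero because $\tr_yX<0$. So these differences are uniformly hyperbolic, and Lemma \ref{oper} provides $\F$.
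\end{proof}

\subsection{Convex operators in dimension three.}
The operators constructed so far are not homogeneous. This cannot be avoided for isotropic laws of power type: if $\F$ is positively homogeneous, the proof of Theorem \ref{T2} applies to $u^+/G(t_k)-u^-/t_k$ without assumption \eqref{one}. Anisotropic laws, which are admitted in the planar theorem of \cite{CDS}, behave differently.

\begin{thm}\label{T3}
There are a convex, positively homogeneous operator $\F$, as close to the Laplacian as we wish, and a sign-changing function $u$ in $\R^3$, homogeneous of degree $\alpha\in(0,1)$, such that
\[\F(D^2u)=0\ \text{ in }\{u\ne0\},\qquad u_\nu^+=g(\nu)\,u_\nu^-\ \text{ on }F(u)\setminus\{0\}.\]
Here $F(u)\setminus\{0\}$ is smooth, and $g$ is positive and continuous.
\end{thm}

For this $u$ the functional of \cite{ACF} is unbounded:
\[\frac1{r^4}\int_{B_r}\frac{|\nabla u^+|^2}{|x|}\,dx\int_{B_r}\frac{|\nabla u^-|^2}{|x|}\,dx=c\,r^{4\alpha-4}.\]

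\begin{proof}
{\it Step 1: a harmonic profile.} For $x_3\ge0$ let $\zeta=(x_1+ix_2)/(|x|+x_3)$. The functions $v_j=(j|x|+x_3)\operatorname{Re}\zeta^j$ are harmonic and homogeneous of degree $1$, and $\partial_3v_j=(1-j^2)\operatorname{Re}\zeta^j$. It follows that $D^2v_2$ and $D^2v_3$ are linearly independent at some point $x_+$ of the open upper hemisphere. It also follows that $D^2v_2\neq0$ off the $x_3$-axis, while $\partial_{11}v_2(e_3)=3/2$.

Fix a small $\tau>0$, and extend $v=v_2+\tau v_3$ evenly in $x_3$. In each closed half-space $D^2v(x)$ is traceless and nonzero, so its kernel is $\R x$. By the identity \eqref{euler}, the map $D^2v/|D^2v|$ is an immersion of each closed hemisphere $S_\pm$. Moreover it can take equal values only at equal or antipodal points. Since $v_2$ is even and $v_3$ is odd, its value at $x_+$ is taken nowhere else. The same holds at the mirror image $x_-$. Choose smooth bumps $\chi_\pm\ge0$, mirror images of each other, supported in small discs around $x_\pm$.

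\smallskip
{\it Step 2: perturbation.} Let $\F_\eta(M)=\tr M+\eta|M|$, with the Euclidean norm, and let $\varphi(x')=v(x',0)+c|x'|$. We look for
\[u=|x|^{-\eps^2}(x_3+\eps v_\pm)\qquad\text{in }\{\pm(x_3+\eps\varphi(x'))\ge0\},\]
where $v_\pm$ are homogeneous of degree $1$ and equal to $\varphi$ on the common boundary. We require that, for some numbers $t_\pm$,
\[\F_\eta(\eps^{-1}D^2u)=t_\pm\chi_\pm\qquad\text{on the unit sphere.}\]
Pulled back to $S_\pm$, this problem depends smoothly on $(\eta,c,\eps)$ near $0$, because $D^2v\ne0$. At $(\eta,c,\eps)=0$ it is solved by $(v_\pm,t_\pm)=(v,0)$. The linearization is the Dirichlet problem for $(\Delta_{S^2}+2)\dot v-\dot t\chi_\pm$. It is invertible under the normalization $\dot v\perp x_3$, since $\int\chi_\pm x_3\ne0$. The implicit function theorem gives solutions with $v_\pm$ close to $v$ in $C^{6,1/2}$.

For $\eps=0$ we have $t_+=t_-$ by symmetry. If also $\eta=0$, Green's formula gives $t_+\int\chi_+x_3=2\pi c$. Hence we can fix small $\eta>0$ and $c$ such that $t_\pm=0$ at $\eps=0$.

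For small $\eps>0$, the sign of $u$ is that of $x_3+\eps\varphi$. By Step 1, the normalized Hessian of $u$ embeds neighborhoods of the two discs, and maps the rest of the sphere away from the images of the discs. So there is a positively homogeneous function $H$ of degree $1$ with $H(\eps^{-1}D^2u)=t_\pm\chi_\pm$ on the sphere, whose $C^2$ norm on $\{|M|=1\}$ is $O(|t_+|+|t_-|)$. The Hessian of $\F_\eta$ at a unit matrix $M$ equals $\eta I$ on $M^\perp$, and $t_\pm\to0$ as $\eps\to0$. Therefore $\F=\F_\eta-H$ is convex and uniformly elliptic for small $\eps$. It vanishes on $D^2u$, and $\alpha=1-\eps^2$.

\smallskip
{\it Step 3: the function $g$.} The ratio $u_\nu^+/u_\nu^-$ is positive, continuous and homogeneous of degree $0$. It is a continuous function of $\nu$ provided $\nabla\varphi$ is injective on the unit circle.

Write $\varphi=|x'|f(\theta)$. For $\tau=c=0$, the curve $\nabla\varphi=3e^{-i\theta}-e^{3i\theta}$ is an astroid, which is simple. So for small $\tau,c$ we only need injectivity on arcs of length $1$. We have $\partial_\theta\nabla\varphi=(f+f'')ie^{i\theta}$, and $f+f''$ is $C^1$-close to $-6\cos2\theta$. On such an arc it changes sign at most once, so $(f+f'')\sin(\theta-\theta_0)$ has one sign for a suitable $\theta_0$. The component of $\nabla\varphi$ along $e^{i\theta_0}$ is then strictly monotone.
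\end{proof}

\subsection{Open cases.}
We do not know whether an isotropic counterexample exists for $n=3$, or whether $g$ in Theorem \ref{T3} can be smooth. For $4\le n\le7$, Theorem \ref{T4} gives counterexamples, but we have not shown that \eqref{one} is necessary. Finally, for $G(t)=Kt$ the ellipticity ratio in Theorem \ref{T1} must blow up as $K\to1$, by \cite[Theorem 3.2]{DS1}. We have not determined the optimal rate.

\end{document}
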